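\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\Div}{div}
\newcommand{\OPS}{\mathrm{OPS}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Comp}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\Gev}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
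\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title{The Kotake--Narasimhan Theorem for subelliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35B65; Secondary 35H20, 35N10, 35A27, 26E10, 32U05}
\keywords{Problem of iterates; analytic vectors; subelliptic systems; analytic hypoellipticity; FBI transform}

\begin{document}

\begin{abstract}
We prove that the analytic vectors of a subelliptic system of scalar differential operators with analytic coefficients are analytic. Nothing is assumed about the number of the operators, their orders or their characteristic set. In particular, every such system is analytic hypoelliptic. For a single accretive operator of even order we show that subellipticity is also necessary, and for arbitrary first order systems we give a necessary and sufficient condition.
\end{abstract}
\maketitle

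\section{Introduction}

\subsection{Historical Background}
Let $\Omega\subseteq\R^n$ be open and let $\sP=\{P_1,\dots,P_\ell\}$ be a system of scalar differential operators with complex valued analytic coefficients in $\Omega$. We write $d_j\geq1$ for the order of $P_j$ and $p_j$ for its principal symbol, where $D=-i\partial$. For a \emph{word} $\alpha\in\{1,\dots,\ell\}^k$, $k\in\N_0$, we put
\[
|\alpha|=k,\qquad P^\alpha=P_{\alpha_1}\cdots P_{\alpha_k},\qquad d_\alpha=d_{\alpha_1}+\dots+d_{\alpha_k}.
\]
A distribution $u$ is an \emph{analytic vector} of $\sP$ if for each open $U\Subset\Omega$ there are $C,h>0$ with
\begin{equation}\label{Vector}
\|P^\alpha u\|_{L^2(U)}\leq Ch^{d_\alpha}\,d_\alpha!\qquad\text{for all words }\alpha .
\end{equation}
By Cauchy's estimates the space $\An(\Omega;\sP)$ of analytic vectors contains the space $\An(\Omega)$ of analytic functions. The problem of iterates asks when the two spaces coincide.

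Kotake and Narasimhan \cite{KN} and Komatsu \cite{Kom} proved that they coincide for an elliptic operator, and Nelson \cite{Ne} did so for elliptic systems of vector fields. These theorems were extended to elliptic systems in Gevrey classes by Bolley and Camus \cite{BC}, and in classes defined by weight matrices by F\"urd\"os \cite{F}. A microlocal version is due to Bolley, Camus and Mattera \cite{BCM}.

It is natural to ask how much of the ellipticity is needed. For a single operator and a non-analytic Gevrey class M\'etivier \cite{Me} showed that it cannot be weakened at all. The same is true in strongly non-quasianalytic classes \cite{FS2}. In the analytic class, however, three families of non-elliptic systems with $\An(\Omega;\sP)=\An(\Omega)$ have been found:
\begin{itemize}
\item single hypoelliptic operators of principal type (Baouendi and M\'etivier \cite{BM});
\item real vector fields satisfying H\"ormander's condition (Damlakhi and Helffer \cite{DH}, Helffer and Mattera \cite{HM});
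\item complex vector fields defining a hypocomplex structure (Barostichi, Cordaro and Petronilho \cite{BCP}).
\end{itemize}
Each of these results rests on the special geometry of the family in question. The first two families share with elliptic systems an a priori estimate in which less than one derivative is lost. We show that such an estimate is sufficient by itself.

This is not what the usual $L^2$-methods suggest. A subelliptic estimate ordinarily yields Gevrey regularity only, as it does for sums of squares \cite{BG,CD}, where at least one derivative is lost. Moreover, our theorem is false for $2\times2$ matrices of operators, see Section \ref{Matrices}.

\subsection{Statement of main results}
We denote the norm of $H^s(\R^n)$ by $\|\cdot\|_s$ and the space of test functions in $V$ by $\D(V)$.

\begin{Def}
The system $\sP$ is \emph{weakly subelliptic} if every point of $\Omega$ has a neighborhood $V$ such that, for some $\eps>0$, $r\in\N$ and $C>0$,
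\begin{equation}\label{Sub}
\|v\|_{r\eps}\leq C\sum_{|\alpha|\leq r}\|P^\alpha v\|_{|\alpha|-d_\alpha},\qquad v\in\D(V).
\end{equation}
We call $\eps$ the \emph{gain}. The system is \emph{subelliptic} if one can always take $r=1$.
\end{Def}

If all operators have order $d$, subellipticity amounts to the familiar local estimate
\[
\|v\|_{d-1+\eps}\leq C\Bigl(\sum_{j=1}^\ell\|P_jv\|_0+\|v\|_0\Bigr),
\]
and ellipticity is the case $\eps=1$. Our main result is the following.

\begin{Thm}\label{Main}
If $\sP$ is subelliptic, or only weakly subelliptic, then $\An(\Omega;\sP)=\An(\Omega)$. Moreover $\sP$ is analytic hypoelliptic: a distribution $u$ is analytic in every open set in which $P_1u,\dots,P_\ell u$ are analytic.
\end{Thm}

\begin{Cor}\label{MainCor}
The conclusions of Theorem \ref{Main} hold under each of the following hypotheses.
\begin{enumerate}
\item The complex symbols $p_1,\dots,p_\ell$ and their iterated Poisson brackets have no common zero in $\Omega\times(\R^n\setminus\{0\})$.
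\item Every distribution $u$ with $P^\alpha u\in H^{|\alpha|-d_\alpha}_{loc}(\Omega)$ for all words $\alpha$ is smooth.
\end{enumerate}
\end{Cor}

For first order systems, (2) says that the theorem of iterates in the smooth category implies the theorem of iterates in the analytic category.

\begin{Rem}
Analytic hypoelliptic operators of principal type are subelliptic \cite{Tr}. Hence Theorem \ref{Main} contains the theorem of \cite{BM} on analytic vectors, as well as the classical elliptic theorems. Corollary \ref{MainCor}(1) extends the theorem on H\"ormander systems from real vector fields to complex operators of any order. Such systems need not be subelliptic, as the examples of Kohn \cite{Koh} show. We do not recover the refinement of \cite{HM} to reduced iterates.

To our knowledge the assertion on analytic hypoellipticity is new too. For one subelliptic operator it is due to Treves \cite{Tr}, and to Tr\'epreau \cite{Tp} in the pseudodifferential case. Their proofs start from conditions on the symbol, and no description of subellipticity by such conditions is known for general systems. For embedded CR manifolds, Nacinovich and Porten \cite{NP} proved the related fact that CR functions extend holomorphically if all of them are smooth.
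\end{Rem}

The proof is quantitative and also applies to classes close to the analytic one. For a sequence $\bM=(M_k)_k$ let $\E^{\{\bM\}}(\Omega)$ be the Roumieu class defined by local bounds $|\partial^\gamma u|\leq Ch^{|\gamma|}M_{|\gamma|}$. Let $\E^{\{\bM\}}(\Omega;\sP)$ be defined by \eqref{Vector} with $M_{d_\alpha}$ in place of $d_\alpha!$. For $M_k=k!^s$ we write $\Gev^s$.

\begin{Thm}\label{Ultra}
Let $\sP$ be weakly subelliptic with gain $\eps$ at every point, and let $\nu>1/\eps$.
\begin{enumerate}
\item Let $\theta_k\geq1$ be an increasing sequence with $\theta_{k^2}=O(\theta_k)$. If $M_k=k!\,\theta_k^k$ and $N_k=k!\,\theta_k^{\nu k}$, then $\E^{\{\bM\}}(\Omega;\sP)\subseteq\E^{\{\bN\}}(\Omega)$.
\item If $s,s'\geq1$ and $1-1/s'=\nu(1-1/s)$, then $\Gev^s(\Omega;\sP)\subseteq\Gev^{s'}(\Omega)$.
\end{enumerate}
\end{Thm}

In particular the theorem of iterates holds without loss in the class $\bigcap_{s>1}\Gev^s$. For operators of principal type this was observed in \cite{FS1}.

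We turn to necessary conditions. An operator $P$ is called \emph{accretive} here if for each $V\Subset\Omega$ there is a constant $C$ with $\real(Pv,v)\geq-C\|v\|_0^2$ for $v\in\D(V)$. For such operators, subellipticity plays in the analytic class the role that ellipticity plays in M\'etivier's theorem.

\begin{Thm}\label{Converse}
Let $P$ be an accretive operator of even order with analytic coefficients and principal symbol $p$. Then the following statements are equivalent:
\begin{enumerate}
\item $\An(V;P)=\An(V)$ for every open $V\subseteq\Omega$.
\item The set $\Char P=\{(x,\xi):\xi\neq0,\ p(x,\xi)=0\}$ contains no integral curve, constant or not, of the Hamilton field of $\imag p$.
\item $P$ is subelliptic.
\end{enumerate}
\end{Thm}

If $p$ is real then (2) means ellipticity; we do not claim the formally self-adjoint case as new, cf.\ \cite{Me}. The operator $D_1^2+x_1^2D_2^2$ shows that a loss of exactly one derivative cannot be allowed in Theorem \ref{Main}.

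For first order systems we can solve the problem without any hypothesis. Write $p_j(x,\xi)=a_j(x)\cdot\xi$ and extend the vector fields $a_j$ holomorphically. For a ball $B\Subset\Omega$ and small $\tau>0$ let $\K(B,\tau)\subseteq\Comp^n$ be the set of all endpoints $y(1)$ of curves
\[
\dot y(s)=\sum_jc_j(s)a_j(y(s)),\qquad y(0)\in B,
\]
where the $c_j$ are complex step functions with $\sum_j|c_j(s)|\leq\tau$. The \emph{polynomial hull} of a bounded set $\K$ consists of the points $z$ with $|f(z)|\leq\sup_\K|f|$ for all polynomials $f$.

\begin{Thm}\label{First}
Let $d_1=\dots=d_\ell=1$ and $x_0\in\Omega$. Then the following statements are equivalent:
\begin{enumerate}
\item Every analytic vector of $\sP$ in a neighborhood of $x_0$ is analytic near $x_0$.
\item For all small balls $B$ centered at $x_0$ and all small $\tau>0$, the polynomial hull of $\K(B,\tau)$ is a neighborhood of $x_0$ in $\Comp^n$.
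\end{enumerate}
\end{Thm}

Condition (2) is a version of hypocomplexity which requires neither involutivity nor constant rank. It does not involve the terms of order zero.

The idea behind Theorem \ref{Main} is as follows. We deform the FBI transform $T_\lambda$ along the complex Hamilton flows of the $p_j$, in the spirit of Sj\"ostrand \cite{Sj}. The bounds \eqref{Vector} then become one pointwise inequality $|T_\lambda u|\leq Ce^{\lambda\Psi}$. Conversely, a holomorphic function bounded by $e^{\mu\Psi}$ gives a test function to which \eqref{Sub} applies, and this gains a power of $\mu$. The Ohsawa--Takegoshi theorem provides a holomorphic substitute for the root $(T_\lambda u)^{\mu/\lambda}$. In this way a gain by a constant factor at one fixed frequency $\mu$ becomes an exponential gain at all frequencies $\lambda$.

In Section \ref{Prelim} we iterate \eqref{Sub} and construct the weight $\Psi$. Section \ref{Fundamental} contains the fundamental estimate. The theorems are proved in Section \ref{Proofs}, and Section \ref{Remarks} discusses their limits.

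\section{Subelliptic systems and complex flows}\label{Prelim}

\subsection{Iteration of the subelliptic estimate}
Let $\OPS^m$ be the space of pseudodifferential operators with symbols in $S^m_{1,0}(\R^n\times\R^n)$. Whenever such operators occur, we multiply the coefficients of the $P_j$ by a cutoff function equal to $1$ on the region considered. If $A\in\OPS^m$, then repeated use of $P_jA=AP_j+[P_j,A]$ gives
\begin{equation}\label{Commute}
P^\alpha A=\sum_\beta A_{\alpha\beta}P^\beta,\qquad A_{\alpha\beta}\in\OPS^{m+(d_\alpha-|\alpha|)-(d_\beta-|\beta|)}.
\end{equation}
Here $\beta$ runs through the words obtained by deleting letters of $\alpha$, and $A_{\alpha\beta}$ is an iterated commutator of $A$ with the deleted operators. It stays in a bounded set when $A$ does.

\begin{Lem}\label{Iterate}
Assume \eqref{Sub}. If $V'\Subset V$ and $K$ is a multiple of $r$, then
\[
\|v\|_{K\eps}\leq C\sum_{|\alpha|\leq K}\|P^\alpha v\|_{|\alpha|-d_\alpha},\qquad v\in\D(V').
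\]
\end{Lem}

\begin{proof}
Let $\Lambda=(1-\Delta)^{1/2}$ and $s\in\R$, and let $\chi\in\D(V)$ be equal to $1$ near $\overline{V'}$. The operator $(1-\chi)\Lambda^s$ is smoothing on functions supported in $V'$. Applying \eqref{Sub} to $\chi\Lambda^sv$ and using \eqref{Commute}, we get
\[
\|v\|_{s+r\eps}\leq C_s\sum_{|\alpha|\leq r}\|P^\alpha v\|_{s+|\alpha|-d_\alpha},\qquad v\in\D(V').
\]
Take $s=(K-r)\eps$. Since $P^\alpha v\in\D(V')$, the same inequality, with the appropriate $s$, applies to each term on the right. After $K/r$ steps we obtain the assertion.
\end{proof}

The next statement reduces Corollary \ref{MainCor} to Theorem \ref{Main}.

\begin{Prop}
Each of the hypotheses in Corollary \ref{MainCor} implies that $\sP$ is weakly subelliptic.
\end{Prop}

\begin{proof}
(1) The commutator $C_\alpha=[P_{\alpha_1},[\dots,P_{\alpha_k}]]$ is a linear combination of the $P^\beta$ with $\beta$ a permutation of $\alpha$. It has order $d_\alpha-|\alpha|+1$, and its symbol of that order is the corresponding Poisson bracket up to a power of $i$. Near a given point, finitely many of the first order operators $\Lambda^{|\alpha|-d_\alpha}C_\alpha$, say those with $|\alpha|\leq r$, form an elliptic system. The elliptic estimate gives \eqref{Sub} with $r\eps=1$.

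(2) The distributions in question form a Fr\'echet space. By the closed graph theorem its inclusion in $H^1_{loc}(\Omega)$ is continuous. This gives \eqref{Sub} with $r\eps=1$ for some $r$.
\end{proof}

\subsection{Phases and amplitudes}
Until the end of Section \ref{Fundamental} we fix an open set $U\Subset\Omega$, a point $x_0\in U$, a vector $\xi_0\in\R^n$, and we put $z_0=x_0-i\xi_0$. We write $B(z_0,\rho)$ for a ball in $\Comp^n$, and $\Pi(\rho)$ for the polydisc of radius $\rho$ centered at $x_0$. We choose $R>0$, independent of $\xi_0$, such that $\Pi(7R)\cap\R^n\subseteq U$ and all coefficients are holomorphic and bounded in $\Pi(7R)$.

A \emph{control} is a step function $c:[0,1]\to\Comp^\ell$. Its size is $|c|=\sup_s\sum_j|c_j(s)|$. For $\lambda\geq1$ we put
\[
Q_c(s)=\sum_jc_j(s)\lambda^{1-d_j}P_j(y,D_y),
\]
and we denote the transpose of this operator by $Q_c^t(s)$. We consider the eikonal equation
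\begin{equation}\label{Eikonal}
\partial_sS_c=\sum_jc_j(s)p_j(y,\partial_yS_c),\qquad S_c(0,z,y)=S_0(z,y):=-\tfrac i2(z-y)^2 ,
\end{equation}
where $z^2=z_1^2+\dots+z_n^2$.

\begin{Lem}\label{WKB}
There are $\tau_0,C_0>0$ with $C_0\tau_0\leq1/e$ such that the following holds for $|c|\leq\tau_0$ and $\lambda\geq1$. On $[0,1]\times B(z_0,2R)\times\Pi(4R)$ there are a solution $S_c$ of \eqref{Eikonal} and functions $a_c^\pm$, the latter depending on $\lambda$, such that
\begin{gather}
|S_c-S_0|\leq C_0|c|,\qquad |a_c^\pm|\leq2,\qquad a_c^\pm=1\ \text{ if $s=0$ or $c=0$},\label{PhaseBound}\\
\bigl|e^{-i\lambda S_c}(\partial_s-iQ_c)(e^{i\lambda S_c}a_c^+)\bigr|\leq(C_0|c|)^{\lfloor\lambda\rfloor},\label{Plus}\\
\bigl|e^{i\lambda S_c}(\partial_s+iQ_c^t)(e^{-i\lambda S_c}a_c^-)\bigr|\leq(C_0|c|)^{\lfloor\lambda\rfloor}.\label{Minus}
\end{gather}
These functions are continuous and piecewise smooth in $s$. They are holomorphic in $z$, in $y$ and in the values of $c$.
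\end{Lem}

\begin{proof}
The Hamilton field of $\sum c_j(s)p_j$ is holomorphic and of size $O(|c|)$ near the graph of $\partial_yS_0(z,\cdot)$. For small $|c|$ its flow exists up to time $1$ and is $O(|c|)$-close to the identity, together with its derivatives. The method of characteristics therefore yields $S_c=S_0+O(|c|)$ for $y\in\Pi(6R)$.

By \eqref{Eikonal}, the terms of order $\lambda$ cancel in both conjugated operators in \eqref{Plus} and \eqref{Minus}. So each of them has the form $\partial_s-L(s)$, where $L=\sum_\gamma l_\gamma\partial_y^\gamma$ has order at most $\max d_j$ and holomorphic coefficients satisfying
\[
|l_0|\leq C|c|,\qquad |l_\gamma|\leq C|c|\lambda^{1-|\gamma|}\quad(\gamma\neq0)\qquad\text{for }y\in\Pi(5R).
\]
Put $b_0=1$ and
\[
b_k(s)=\int_{0<s_1<\dots<s_k<s}L(s_k)\cdots L(s_1)1\,ds_1\cdots ds_k ,
\]
so that $\partial_sb_k=Lb_{k-1}$. Let $1\leq k\leq\lambda$ and shrink the polydisc by $R/k$ after each of the $k$ factors. By Cauchy's estimates each factor then has norm at most $C'|c|k$ with respect to the supremum norms. The simplex has volume at most $1/k!$, so $|b_k|$ and $|\partial_sb_k|$ are at most $(C_0|c|)^k$ on $\Pi(4R)$ for a suitable $C_0$. The sum $a=\sum_{k<\lfloor\lambda\rfloor}b_k$ satisfies $(\partial_s-L)a=-\partial_sb_{\lfloor\lambda\rfloor}$ and has the required properties once $C_0\tau_0\leq1/e$.
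\end{proof}

\subsection{The weights}
Let $B_0=\{y\in\R^n:|y-x_0|\leq3R\}$. Fix a test function $\chi$ supported in $B_0$ with $\chi(y)=1$ for $|y-x_0|\leq2R$. The FBI transform of $u\in\D'(U)$ is the entire function
\[
T_\lambda u(z)=\bigl\langle u,\chi e^{-i\lambda S_0(z,\cdot)}\bigr\rangle=\int e^{-\lambda(z-y)^2/2}\chi(y)u(y)\,dy .
\]
For $z\in B(z_0,R)$ and $0<\tau\leq\tau_0$ we define
\[
\Phi_c(z)=\max_{y\in B_0}\imag S_c(1,z,y),\qquad \Psi_\tau(z)=\inf_{|c|\leq\tau}\Phi_c(z).
\]
Since $\imag S_0(z,y)=\frac12|\imag z|^2-\frac12|\real z-y|^2$ for real $y$, we have $\Phi_0(z)=\frac12|\imag z|^2$. By \eqref{PhaseBound} the functions $\Phi_c$, and hence the $\Psi_\tau$, have a common Lipschitz constant, and
\begin{equation}\label{Weights}
\Phi_0-C_0\tau\leq\Psi_\tau\leq\Phi_0 .
\end{equation}
The weight $\Psi_\tau$ decreases as $\tau$ increases. In general it is not plurisubharmonic.

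\section{The fundamental estimate}\label{Fundamental}

Fix $\sigma\in\N_0$ and let $H^{-\sigma}(U)$ be the dual of $H_0^\sigma(U)$. For an integer $N$ with $1\leq N\leq\lambda$ we put
\[
[u]_{\lambda,N}=\max_{|\alpha|\leq N}\frac{N^{|\alpha|}}{|\alpha|!}\,\lambda^{-d_\alpha}\|P^\alpha u\|_{H^{-\sigma}(U)} .
\]
Our first step is valid for every system $\sP$.

\begin{Prop}\label{Pointwise}
There are $\kappa\in(0,\tau_0]$ and $C>0$ such that for $1\leq N\leq\lambda$, $0<\tau\leq\kappa N/\lambda$ and all $u\in\D'(U)$,
\[
|T_\lambda u(z)|\leq C\lambda^\sigma[u]_{\lambda,N}\,e^{\lambda\Psi_\tau(z)},\qquad z\in B(z_0,R).
\]
\end{Prop}

\begin{proof}
We may assume $[u]_{\lambda,N}=1$. Let $\kappa\leq e^{-2}$ and $|c|\leq\tau$. Put $u_0=u$ and
\[
u_k(s)=i^k\int_{0<s_1<\dots<s_k<s}Q_c(s_k)\cdots Q_c(s_1)u\,ds_1\cdots ds_k .
\]
For $k\leq N$ the integrand has norm at most $(\tau\lambda/N)^kk!\leq\kappa^kk!$ in $H^{-\sigma}(U)$. Hence $\|u_k\|\leq\kappa^k$ and $\|\partial_su_k\|\leq k\kappa^k$ in this norm. The sum $\tilde u=\sum_{k<N}u_k$ satisfies
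\[
\tilde u(0)=u,\qquad\|\tilde u(s)\|\leq2,\qquad\|(\partial_s-iQ_c)\tilde u\|=\|\partial_su_N\|\leq e^{-N}.
\]
Fix $z\in B(z_0,R)$ and let $G=e^{-i\lambda S_c}a_c^-$. Then
\[
\frac{d}{ds}\langle\tilde u,\chi G\rangle=\langle(\partial_s-iQ_c)\tilde u,\chi G\rangle+\langle\tilde u,\chi(\partial_s+iQ_c^t)G\rangle+i\langle\tilde u,[Q_c^t,\chi]G\rangle .
\]
For $y\in B_0$ and all $s$ we have, by \eqref{PhaseBound} and \eqref{Weights},
\[
\imag S_c(s,z,y)\leq\Phi_c(z)+2C_0\tau-\tfrac12|\real z-y|^2 .
\]
Moreover $|\real z-y|\geq R$ on $\supp\nabla\chi$. Each $y$-derivative costs at most a factor $C\lambda$. Using \eqref{Minus} and Cauchy's estimates for the second term, we find
\[
\Bigl|\frac{d}{ds}\langle\tilde u,\chi G\rangle\Bigr|\leq C\lambda^\sigma e^{\lambda\Phi_c(z)+2C_0\kappa N}\bigl(e^{-N}+e^{-\lfloor\lambda\rfloor}+e^{-\lambda R^2/2}\bigr).
\]
If $2C_0\kappa\leq\min(1,R^2/2)$, the right-hand side is at most $3C\lambda^\sigma e^{\lambda\Phi_c(z)}$. By the definition of $\Phi_c$, the value of $\langle\tilde u,\chi G\rangle$ at $s=1$ is also $O(\lambda^\sigma e^{\lambda\Phi_c(z)})$. Its value at $s=0$ is $T_\lambda u(z)$. The constants do not depend on $c$, so we may take the infimum over $c$.
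\end{proof}

The second step reverses the first one. It is the only place where subellipticity is used.

\begin{Prop}\label{Polynomial}
Assume that $\xi_0\neq0$ and that \eqref{Sub} holds in a neighborhood $V$ of $x_0$. Let $K$ be a multiple of $r$. Then there are $\rho,C>0$ and $\tau_1\in(0,1)$ with the following property. If $\mu\geq K+1$, $0<\tau\leq\tau_1$, and $w$ is holomorphic with $|w|\leq e^{\mu\Psi_\tau}$ in $B(z_0,R/2)$, then
\[
|w(z_1)|\leq C\mu^{n-K\eps}\tau^{-K}e^{\mu\Phi_0(z_1)},\qquad z_1\in B(z_0,\rho).
\]
\end{Prop}

\begin{proof}
Choose $\rho$ such that $8\rho<\min(|\xi_0|,R/2)$ and $\{|y-x_0|\leq8\rho\}\subseteq V$. We use Lemma \ref{WKB} with $\mu$ in place of $\lambda$. All constants below are independent of $w$, $\mu$, $\tau$ and $z_1=x_1-i\xi_1$.

For real $y,\eta$ let $\zeta(y,\eta)\in[0,1]$ be a fixed smooth function of $|y-i\eta-z_1|$, equal to $1$ when this distance is at most $5\rho$ and to $0$ when it is at least $6\rho$. Put
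\[
W(y,\eta)=e^{i\mu S_0(y-i\eta,y)}w(y-i\eta)=e^{-\mu|\eta|^2/2}w(y-i\eta),\qquad f(y)=\int\zeta(y,\eta)W(y,\eta)\,d\eta .
\]
Since $\Psi_\tau\leq\Phi_0$, we have $|W|\leq1$. Let $\chi_0$ be a test function supported in $\{|x|\leq5\rho/2\}$ and equal to $1$ for $|x|\leq2\rho$, and put
\[
A=\chi_0(x-x_0)\,\chi_0(D/\mu-\xi_0).
\]
We are going to apply Lemma \ref{Iterate} to $v=Af$.

\emph{Step 1: negligible terms.} Call a function \emph{negligible} if it has the form $\int b(y,\eta)W(y,\eta)\,d\eta$, where $b$ is smooth, supported in $\{4\rho\leq|y-i\eta-z_0|\leq7\rho\}$, and all derivatives of $b$ are $O(\mu^m)$ for one fixed $m$. We claim that
\begin{equation}\label{Negligible}
\|E_1AE_2g\|_s=O(\mu^{-\infty})
\end{equation}
for every negligible $g$, every $s$, and all differential operators $E_1,E_2$ with smooth coefficients.

Write $W=e^{i\mu y\cdot\eta}\widetilde W$. The function $\widetilde W$ is holomorphic in $y$, and $|w|\leq e^{\mu\Phi_0}$ gives $|\widetilde W(y+iy',\eta)|\leq e^{\mu|y'|^2/2}$. By Cauchy's estimates, $\partial_y^\gamma\widetilde W=O(\mu^{|\gamma|/2})$ for real $y$. Any derivative of $AE_2g$ at $x$ is an integral
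\[
\iiint e^{i\mu((x-y)\cdot\xi+y\cdot\eta)}\,\tilde b(x,\xi,y,\eta)\,\widetilde W(y,\eta)\,dy\,d\xi\,d\eta ,
\]
where $\tilde b$ has support in a fixed compact set and all its derivatives are bounded by a fixed power of $\mu$. On this support $|x-i\xi-z_0|\leq3.6\rho$ and $|y-i\eta-z_0|\geq4\rho$. So the gradient $(\eta-\xi,x-y)$ of the phase with respect to $(y,\xi)$ is bounded away from zero. Each integration by parts gains a factor $\mu^{-1/2}$, and \eqref{Negligible} follows.

\emph{Step 2: the iterates of $f$.} We claim that for $|\beta|=k\leq K$,
\begin{equation}\label{Iterates}
P^\beta f=\mu^{d_\beta-k}f_\beta+g_\beta,\qquad\|f_\beta\|_0\leq C\tau^{-k},\qquad g_\beta\text{ negligible}.
\end{equation}
This is clear for $k=0$. For $k\geq1$ and $t\in\Comp^k$ let $c=c(t)$ be the control for which
\[
Q_c(s)=kt_j\,\mu^{1-d_{\beta_j}}P_{\beta_j}\qquad\text{when }\ \frac{k-j}{k}<s<\frac{k-j+1}{k},\quad j=1,\dots,k.
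\]
Then $|c|=k\max|t_j|$. Consider the holomorphic function
\[
F(t,z,y)=e^{i\mu S_c(1,z,y)}a_c^+(1,z,y)\,w(z).
\]
By \eqref{Plus}, the function $e^{i\mu S_c}a_c^+$ is annihilated by $\partial_s-iQ_c$ up to an error which vanishes to order $\lfloor\mu\rfloor>k$ at $t=0$. Hence the Taylor expansion of $F$ in $t$ agrees to order $k$ with the formal series
\[
\exp\bigl(it_1\mu^{1-d_{\beta_1}}P_{\beta_1}\bigr)\cdots\exp\bigl(it_k\mu^{1-d_{\beta_k}}P_{\beta_k}\bigr)F(0,z,y),
\]
where the operators act in $y$. In particular
\begin{equation}\label{Taylor}
\partial_{t_1}\cdots\partial_{t_k}F=i^k\mu^{k-d_\beta}P^\beta F\qquad\text{at }t=0.
\end{equation}

We have $\partial_yS_c=i(z-y)+O(|c|)$. So if $|c|\leq\tau_1$ and $\tau_1<\tau_0$ is small, then for $(y,\eta)$ near $\supp\zeta$ the equation
\[
\partial_yS_c(1,z,y)=\eta
\]
has a solution $z=Z(t,y,\eta)=y-i\eta+O(|c|)$ in $B(z_0,8\rho)$. It is holomorphic in $t$ and real analytic in $(y,\eta)$, with bounded derivatives. For small $\tau_1$ the function $\imag S_c(1,z,\cdot)$ is concave on $B_0$. If $z=Z(t,y,\eta)$, its gradient vanishes at $y$, because $\eta$ is real. Therefore $\imag S_c(1,Z,y)=\Phi_c(Z)$. The hypothesis on $w$ now gives the decisive bound
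\begin{equation}\label{Key}
|F(t,Z(t,y,\eta),y)|\leq2e^{\mu(\Psi_\tau(Z)-\Phi_c(Z))}\leq2\qquad\text{if }\max|t_j|\leq\tau/k .
\end{equation}

Let $J=\det(i\partial_\eta Z)$, so that $J=1$ at $t=0$. For a holomorphic function $G(t,z,y)$ and a smooth function $b(t,y,\eta)$ vanishing for $(y,\eta)\notin\supp\zeta$, put
\[
I(b,G)(t,y)=\int b(t,y,\eta)\,G(t,Z(t,y,\eta),y)\,J\,d\eta .
\]
Then $I(\zeta,F)(0,\cdot)=f$. By \eqref{Key}, $I(\zeta,F)$ is bounded and holomorphic in $t$ for $\max|t_j|<\tau/k$. Cauchy's estimates show that
\[
f_\beta:=i^{-k}\,\partial_{t_1}\cdots\partial_{t_k}I(\zeta,F)(0,\cdot)
\]
is $O(\tau^{-k})$. It is supported in a fixed ball, so $\|f_\beta\|_0\leq C\tau^{-k}$.

To compare $f_\beta$ with $P^\beta f$, restrict $t$ to real values. Let $\partial$ be one of the derivatives $\partial_{t_j},\partial_{y_j}$ and put $X=(\partial_\eta Z)^{-1}\partial Z$. Jacobi's formula and the Piola identity give $\partial J=\Div_\eta(XJ)$. Hence
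\[
\partial\bigl(G(t,Z,y)J\bigr)=(\partial G)(t,Z,y)\,J+\Div_\eta\bigl(X\,G(t,Z,y)J\bigr),
\]
where $\partial G$ is taken at fixed $z$. An integration by parts yields
\[
\partial I(b,G)=I(b,\partial G)+I(\partial b-X\cdot\nabla_\eta b,\,G).
\]
By induction, any derivative of $I(\zeta,F)$ in $(t,y)$ is obtained by differentiating $F$ alone, up to finitely many terms $I(b,G)$ in which $b$ is independent of $\mu$ and supported in $\supp\nabla\zeta$, and $G$ is a derivative of $F$ in $(t,y)$. At $t=0$ such a $G$ is the product of $e^{i\mu S_0}w$ and a holomorphic function bounded by a power of $\mu$. These terms are therefore negligible. Now \eqref{Taylor} implies \eqref{Iterates}.

\emph{Step 3: the subelliptic estimate.} The symbol of $A$ is supported where $|\xi|$ is comparable to $\mu$. Hence $\mu^mA$ is bounded in $\OPS^m$ for every $m$. In \eqref{Commute} the operators $\mu^{d_\beta-|\beta|}A_{\alpha\beta}$ are thus bounded in $\OPS^{d_\alpha-|\alpha|}$. Each $A_{\alpha\beta}$ is also a sum of operators of the form $E_1AE_2$. By \eqref{Iterates} and \eqref{Negligible},
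\[
\|P^\alpha Af\|_{|\alpha|-d_\alpha}\leq C\sum_\beta\|f_\beta\|_0+O(\mu^{-\infty})\leq C\tau^{-K},\qquad|\alpha|\leq K.
\]
Lemma \ref{Iterate} gives $\|Af\|_{K\eps}\leq C\tau^{-K}$.

\emph{Step 4: the value $w(z_1)$.} The Gaussian
\[
g(y)=e^{-\mu(z_1-y)^2/2-\mu\Phi_0(z_1)}=e^{i\mu\xi_1\cdot(x_1-y)-\mu|x_1-y|^2/2}
\]
satisfies $\|g-A^tg\|_0=O(\mu^{-\infty})$ and $\|g\|_{-K\eps}\leq C\mu^{-K\eps}$. Therefore
\begin{equation}\label{Pairing}
|\langle f,g\rangle|\leq|\langle Af,g\rangle|+O(\mu^{-\infty})\leq C\mu^{-K\eps}\tau^{-K}.
\end{equation}
For $z=y-i\eta$ we have $(z_1-y)^2+|\eta|^2=|z-z_1|^2-2i\xi_1\cdot(z_1-z)$. Hence
\[
e^{\mu\Phi_0(z_1)}\langle f,g\rangle=\iint\zeta\,e^{-\mu|z-z_1|^2/2}\,e^{i\mu\xi_1\cdot(z_1-z)}w(z)\,dy\,d\eta=w(z_1)\iint\zeta\,e^{-\mu|z-z_1|^2/2}\,dy\,d\eta ,
\]
by the mean value property, since $\zeta$ is radial about $z_1$. The last integral is at least $\mu^{-n}/C$. Together with \eqref{Pairing} this proves the proposition.
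\end{proof}

The third step removes the frequency from the statement. We need the Ohsawa--Takegoshi theorem \cite{OT} for extension from a point, in the form in which Demailly \cite{De} used it to approximate plurisubharmonic functions:

\smallskip
\emph{Let $\psi$ be plurisubharmonic in $B(z_0,R)$ and $\psi(z_1)>-\infty$. Then there is a holomorphic function $w$ in $B(z_0,R)$ with $w(z_1)=e^{\psi(z_1)}$ and $\int|w|^2e^{-2\psi}\leq C$, where $C$ depends only on $n$ and $R$.}

\begin{Prop}\label{PSH}
Assume that $\xi_0\neq0$ and that \eqref{Sub} holds near $x_0$. Let $\nu>1/\eps$. Then there are $\rho,\tau_1,\delta>0$ such that for $0<\tau\leq\tau_1$ every plurisubharmonic function $\varphi\leq\Psi_\tau$ in $B(z_0,R)$ satisfies
\[
\varphi\leq\Phi_0-\delta\tau^\nu\qquad\text{in }B(z_0,\rho).
\]
\end{Prop}

\begin{proof}
Choose a multiple $K$ of $r$ with $\nu(K\eps-2n)\geq K$, and take $\rho,\tau_1$ from Proposition \ref{Polynomial}. Put $\mu=\delta^{-1}\tau^{-\nu}$, where $\delta\leq1/(K+1)$ will be fixed below. Let $z_1\in B(z_0,\rho)$ with $\varphi(z_1)>-\infty$, and let $w$ be the function given by the Ohsawa--Takegoshi theorem for $\psi=\mu\varphi$. Then $\int|w|^2e^{-2\mu\Psi_\tau}\leq C$. The weights $\Psi_\tau$ are uniformly Lipschitz, so the mean value inequality on balls of radius $R/(2\mu)$ gives $|w|\leq C\mu^ne^{\mu\Psi_\tau}$ in $B(z_0,R/2)$. By Proposition \ref{Polynomial},
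\[
e^{\mu(\varphi(z_1)-\Phi_0(z_1))}\leq C\mu^{2n-K\eps}\tau^{-K}\leq C\delta^{K\eps-2n}.
\]
For small $\delta$ the right-hand side is at most $1/e$. Then $\varphi(z_1)\leq\Phi_0(z_1)-1/\mu$, as claimed.
\end{proof}

\begin{Cor}[Fundamental estimate]\label{FundCor}
Under the assumptions of Proposition \ref{PSH} there are $\rho,\delta,C>0$ such that for $1\leq N\leq\lambda$, all $u\in\D'(U)$ and all $z\in B(z_0,\rho)$,
\[
|T_\lambda u(z)|\leq C\lambda^\sigma[u]_{\lambda,N}\exp\bigl(\lambda\Phi_0(z)-\delta\lambda(N/\lambda)^\nu\bigr).
\]
\end{Cor}

\begin{proof}
We may assume $0<[u]_{\lambda,N}<\infty$ and $T_\lambda u\not\equiv0$. Let $\tau=\min(\kappa,\tau_1)N/\lambda$. By Proposition \ref{Pointwise} the plurisubharmonic function
\[
\varphi=\frac1\lambda\log\frac{|T_\lambda u|}{C\lambda^\sigma[u]_{\lambda,N}}
\]
is at most $\Psi_\tau$. Apply Proposition \ref{PSH}.
\end{proof}

\section{Proof of the main theorems}\label{Proofs}

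\subsection{Proof of Theorems \ref{Main} and \ref{Ultra}}
Let $x_0\in U\Subset\Omega$, let \eqref{Sub} hold near $x_0$, and let $\nu>1/\eps$. Let $\theta_k\geq1$ be increasing and suppose that, for some $\sigma\in\N_0$ and $h\geq1$,
\begin{equation}\label{Hyp}
\|P^\alpha u\|_{H^{-\sigma}(U)}\leq C\,(h\,d_\alpha\,\theta_{d_\alpha})^{d_\alpha}\qquad\text{for all words }\alpha .
\end{equation}
Put $d=\max d_j$. For large $\lambda$ let $N$ be the largest integer with $ehdN\theta_{dN}\leq\lambda$. If $|\alpha|=k\leq N$, then $k\leq d_\alpha\leq dk$, and so
\[
\lambda^{-d_\alpha}\|P^\alpha u\|_{H^{-\sigma}(U)}\leq C\Bigl(\frac{k}{eN}\Bigr)^{d_\alpha}\leq C\Bigl(\frac{k}{eN}\Bigr)^{k}\leq C\frac{k!}{N^k}.
\]
Thus
\begin{equation}\label{Bounded}
[u]_{\lambda,N}\leq C .
\end{equation}
We apply Corollary \ref{FundCor} to all unit vectors $\xi_0$. By compactness there are $\delta,\lambda_0>0$ and a neighborhood of $x_0-iS^{n-1}$ in which
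\begin{equation}\label{Decay}
|T_\lambda u|\leq C\lambda^\sigma e^{\lambda\Phi_0-\omega(\lambda)}\quad\text{for }\lambda\geq\lambda_0,\qquad\omega(\lambda):=\delta\lambda(N/\lambda)^\nu .
\end{equation}

We now use Lebeau's inversion formula \cite[Section 9.6]{H1},
\[
\chi u(x)=\frac1{2(2\pi)^n}\int_0^\infty\!\!\int_{S^{n-1}}e^{-\lambda/2}\Bigl(1+\frac{\xi\cdot D_z}{\lambda}\Bigr)T_\lambda u(x-i\xi)\,\lambda^{n-1}\,d\xi\,d\lambda ,
\]
which holds in the sense of distributions. The part of the integral with $\lambda\leq\lambda_0$ is an entire function of $x$. In the remaining part we apply Cauchy's estimates to \eqref{Decay}, on polydiscs of radius $\min(\rho',k/\lambda)$ with $\rho'$ small and fixed. On such a polydisc $\lambda\Phi_0\leq\lambda/2+Ck$. Hence near $x_0$ the derivatives of order $k\geq1$ of this part are bounded by
\begin{equation}\label{Moments}
C^{k+1}\int_{\lambda_0}^\infty(\lambda+k)^{k+n+\sigma}e^{-\omega(\lambda)}\,d\lambda .
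\end{equation}

If $\theta_k\equiv1$, then $\omega(\lambda)\geq\lambda/C$ and \eqref{Moments} is at most $C^{k+1}k!$. So $u$ is analytic near $x_0$. This applies to every analytic vector. It also applies to a distribution $u$ for which all $P_ju$ are analytic near $\overline U$. Indeed, $u\in H^{-\sigma}(U)$ for some $\sigma$, and for nonempty words \eqref{Hyp} follows from Cauchy's estimates for the $P_ju$. This proves Theorem \ref{Main}.

If $\theta_k=k^{s-1}$, then $N\geq\lambda^{1/s}/C$ and $\omega(\lambda)\geq\lambda^{1/s'}/C$. So \eqref{Moments} is at most $C^{k+1}k!^{s'}$. This proves Theorem \ref{Ultra}(2).

Finally let $\theta_{k^2}=O(\theta_k)$. Then $\theta_k$ is bounded by a power of $\log k$ for large $k$. We have $N\geq\lfloor\lambda/(ehd\theta_{\lceil\lambda\rceil})\rfloor$ and hence $\omega(\lambda)\geq\lambda/(C\theta_{\lceil\lambda\rceil}^\nu)$. For $\lambda\geq k^4$ we use $\omega(\lambda)\geq\sqrt\lambda/C$ and see that this part of the integral in \eqref{Moments} is bounded independently of $k$. For $\lambda\leq k^4$ we have $\omega(\lambda)\geq\lambda/(C\theta_k^\nu)$, so this part is at most
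\[
(Ck\theta_k^\nu)^{k+n+\sigma+1}\leq C_1^{k+1}k!\,\theta_k^{\nu k}.
\]
This proves Theorem \ref{Ultra}(1). \qed

\subsection{Proof of Theorem \ref{First}}
Here and in the next subsection we need a standard consequence of Baire's theorem.

\begin{Lem}\label{Baire}
Let $X$ be a Banach space continuously embedded in $L^2(V)$, all of whose elements are analytic near $x_0\in V$. Then they extend holomorphically to one complex ball centered at $x_0$, on which $|u|\leq C\|u\|_X$.
\end{Lem}

\begin{proof}
The set of $u\in X$ which extend to $B(x_0,1/j)$ with bound $j$ is convex and symmetric, and it is closed by Montel's theorem. These sets cover $X$, so one of them is a neighborhood of $0$.
\end{proof}

Assume (1), and let $B$ and $\tau$ be small. For holomorphic $f$, the solution $e^{itP_j}f$ of $\partial_tF=iP_jF$, $F|_{t=0}=f$, is the composition of $f$ with the flow of $a_j$ at the complex time $t$, multiplied by a factor of modulus at most $e^{C|t|}$. So for a polynomial $f$ and $\max|t_j|\leq\tau/k$, the function $e^{it_1P_{\alpha_1}}\cdots e^{it_kP_{\alpha_k}}f$ is bounded on $B$ by $C\sup_{\K(B,\tau)}|f|$, with $C$ independent of $k$. Cauchy's estimates in $t$ give
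\[
\|f\|_X:=\sup_\alpha\,(\tau/|\alpha|)^{|\alpha|}\|P^\alpha f\|_{L^2(B)}\leq C\sup_{\K(B,\tau)}|f| .
\]
The Banach space $X$ defined by this norm consists of analytic vectors in $B$. By Lemma \ref{Baire}, $|f(z)|\leq C\sup_{\K(B,\tau)}|f|$ for all polynomials $f$ and all $z$ in a fixed complex neighborhood of $x_0$. Applying this to the powers of $f$, we may replace $C$ by $1$. This is (2).

Assume (2). The following argument is a form of the Baouendi--Treves approximation \cite{BT}. We use Sections \ref{Prelim} and \ref{Fundamental} with $\xi_0=0$. Equation \eqref{Eikonal} is now a transport equation, and $S_c(1,z,y)=S_0(z,Y_c(y))$, where $Y_c$ is the time one map of $\dot y=\sum c_j(1-s)a_j(y)$. For small $|c|$ this map is $C^1$-close to the identity. Hence $\real\,(Y_c(y')-Y_c(y))^2\geq0$ for $y,y'\in B_0$, which means that $\Phi_c(Y_c(y'))\leq0$ for $y'$ near $x_0$. It follows that $\Psi_\tau\leq0$ on $\K(B,\tau)$ if $B$ and $\tau$ are small.

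Let $u$ be an analytic vector near $\overline U$. Then \eqref{Bounded} holds with $\sigma=0$ and $N\geq\lambda/C$. By Proposition \ref{Pointwise} there is a small $\tau$ such that $|T_\lambda u|\leq C$ on $\K(B,\tau)$ for all large $\lambda$. Since $T_\lambda u$ is entire, the same bound holds on the polynomial hull, hence in a complex neighborhood of $x_0$. By \cite[Theorem 9.6.3]{H1}, a point $(x_0,\xi)$ lies outside the analytic wave front set of $u$ if $|T_\lambda u|\leq Ce^{\lambda(|\xi|^2/2-\delta)}$ near $x_0-i\xi$ for some $\delta>0$. This is the case for all small $\xi\neq0$, so $u$ is analytic near $x_0$. \qed

\subsection{Proof of Theorem \ref{Converse}}
Let $d\geq2$ be the order of $P$. The implication (3)$\Rightarrow$(1) is Theorem \ref{Main}.

Accretivity implies $\real p\geq0$. The function $\imag p$ is constant along its own Hamilton curves. So by analyticity, (2) says that $\real p$ vanishes to finite order along the Hamilton curve of $\imag p$ through any point of $\Char P$. A symbol with these two properties is subelliptic by the theorem of Egorov and H\"ormander \cite[Theorem 27.1.11]{H4}. Thus (2)$\Rightarrow$(3).

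Now assume (1), and suppose that $\Char P$ contains a Hamilton curve of $\imag p$. Let $\Omega_0\Subset\Omega$ be a ball centered at the projection of one of its points. Adding a constant to $P$ does not change its analytic vectors, so we may assume $\real(Pv,v)\geq0$ on $\D(\Omega_0)$. The formal adjoint of $P$ then has the same property.

By a theorem of Phillips \cite[Chapter IV, \S4]{SF}, if $A_1,A_2$ are densely defined operators in a Hilbert space with $\real(A_jv,v)\geq0$ and $A_1\subseteq A_2^*$, then there is a maximal accretive operator $A$ with $A_1\subseteq A\subseteq A_2^*$. So there is a contraction semigroup $e^{-tA}$ on $L^2(\Omega_0)$ such that the domain of $A$ contains $\D(\Omega_0)$ and $A$ acts as $P$ in the sense of distributions.

For a ball $V\subseteq\Omega_0$ with center $x_*$, let $X$ be the Banach space with norm
\[
\|u\|_X=\sup_k9^{-k}k!^{-d}\|P^ku\|_{L^2(V)} .
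\]
Its elements are analytic by (1). Fix $\chi_*\in\D(V)$ equal to $1$ near $x_*$, and for $\xi_*\neq0$ put
\[
g_\lambda(x)=\lambda^{n/4}\chi_*(x)\,e^{i\lambda\xi_*\cdot(x-x_*)-\lambda|\xi_*||x-x_*|^2/2}.
\]
Lemma \ref{Baire} and a shift of the contour near $x_*$ give a number $\delta>0$, depending on $V$ but not on $\xi_*$, such that
\begin{equation}\label{Gain}
|(u,g_\lambda)|\leq C\lambda^{n/4}e^{-\delta\lambda|\xi_*|}\|u\|_X,\qquad u\in X.
\end{equation}

\begin{Lem}\label{Beam}
Let $(x(t),\xi(t))$, $0\leq t\leq t_*$, be a Hamilton curve of $\imag p$ in $\Char P$ over $\Omega_0$ which ends at $(x_*,\xi_*)$, where $t_*>0$. Suppose that either
\[
\text{\rm(a)}\quad x(0)\notin\overline V\ \text{ and }\ T\geq2t_*,\qquad\text{or}\qquad\text{\rm(b)}\quad T=t_*.
\]
Then $\delta|\xi_*|\leq d\,T^{-1/(d-1)}$.
\end{Lem}

\begin{proof}
We first construct a Gaussian beam, cf.\ \cite{Ra}. Put $q=-ip$. The function $\real p\geq0$ vanishes on the curve. So on the curve we have $q=0$ and $\nabla q=\nabla\imag p$, and the Hessian $(\real p)''$ is positive semidefinite. A solution $w=(y,\eta)$ of the linearized system
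\[
\dot y=q_{\xi x}y+q_{\xi\xi}\eta,\qquad\dot\eta=-q_{xx}y-q_{x\xi}\eta
\]
satisfies $\frac d{dt}\imag(\eta\cdot\bar y)=\bar w\cdot(\real p)''w\geq0$. Hence the solutions with $\eta(0)=iy(0)$ form at time $t$ a graph $\eta=\Gamma(t)y$, where $\Gamma(t)$ is symmetric, $\imag\Gamma(t)>0$, and
\[
\dot\Gamma+q_{xx}+q_{x\xi}\Gamma+\Gamma q_{\xi x}+\Gamma q_{\xi\xi}\Gamma=0 .
\]
Also $\xi\cdot\dot x=0$ by Euler's identity. Therefore
\[
\phi(t,x)=\xi(t)\cdot(x-x(t))+\tfrac12\Gamma(t)(x-x(t))\cdot(x-x(t))
\]
solves $\partial_t\phi+q(x,\partial_x\phi)=O(|x-x(t)|^3)$. Let $v_\lambda(t)=\lambda^{n/4}a(t)\chi_1(x-x(t))e^{i\lambda\phi}$, where $\chi_1$ is a cutoff function with small support, equal to $1$ near $0$. In case (a) we arrange that $v_\lambda(0)=0$ in $V$. We take for $a$ a nowhere vanishing solution of the linear differential equation which removes the term of order $\lambda^0$ on the curve. Then
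\[
\|(\partial_t+\lambda^{1-d}P)v_\lambda(t)\|_0=O(\lambda^{-1/2}),\qquad\|\lambda^{1-d}Pv_\lambda(0)\|_0=O(\lambda^{1/2}).
\]
Put $w_\lambda(t)=\exp(-t\lambda^{1-d}A)v_\lambda(0)$ for $t\geq0$. This function is bounded in $L^2(\Omega_0)$ and has Lipschitz constant $O(\lambda^{1/2})$. By Duhamel's formula $\|w_\lambda(t_*)-v_\lambda(t_*)\|\to0$. The inner product of two centered Gaussians is not zero, so
\begin{equation}\label{Nonzero}
\lim_{\lambda\to\infty}|(w_\lambda(t_*),g_\lambda)|>0 .
\end{equation}

Next we average $w_\lambda$ in time. Let $M=\lceil\lambda T^{-1/(d-1)}\rceil$ and $l_j=\frac14TM^{d-1}\max(M,j)^{-d}$ for $j\geq1$, so that $\sum l_j\leq T/2$. Start with the characteristic function of $[-T,T]$ in case (a), and of $[T/2,3T/2]$ in case (b). Convolve it with the normalized characteristic functions of all the intervals $[-l_j/2,l_j/2]$. The resulting function $f_1$ equals $1$ near $t_*$, and in case (b) it vanishes near $0$. Moreover
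\[
|f_1^{(j)}|\leq\frac{2^j}{l_1\cdots l_j}\leq(8\lambda^{1-d})^j\,j!^d\,e^{dM}.
\]
Let $f_2$ be a Schwartz function with integral $1$ whose Fourier transform is supported in $[-1,1]$. By Bernstein's inequality $\|f_2^{(j)}\|_{L^1}\leq\|f_2\|_{L^1}$. Put
\[
f(t)=f_1(t)\,\lambda^{3/4}f_2\bigl(\lambda^{3/4}(t-t_*)\bigr),\qquad u_\lambda=\int_0^\infty f(t)w_\lambda(t)\,dt .
\]
The Lipschitz bound gives $\|u_\lambda-w_\lambda(t_*)\|=O(\lambda^{-1/4})$, so \eqref{Nonzero} holds for $u_\lambda$ as well.

The boundary terms produced by integration by parts in $t$ vanish in $V$ in both cases. Hence
\[
P^ku_\lambda=\lambda^{(d-1)k}\int_0^\infty f^{(k)}(t)w_\lambda(t)\,dt\qquad\text{in }V .
\]
By the Leibniz rule and the inequality $y^j\leq j!^d\exp(d\,y^{1/d})$ for $y\geq0$,
\[
\|P^ku_\lambda\|_{L^2(V)}\leq Ce^{dM}\sum_{j=0}^k\binom kj8^jj!^d\lambda^{(d-1/4)(k-j)}\leq C\,9^kk!^d\exp\bigl(dM+d\lambda^{1-1/(4d)}\bigr).
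\]
So $\|u_\lambda\|_X\leq\exp\bigl(d\lambda T^{-1/(d-1)}+o(\lambda)\bigr)$. Since $(u_\lambda,g_\lambda)$ does not tend to $0$, the assertion follows from \eqref{Gain}.
\end{proof}

We can now complete the proof of (1)$\Rightarrow$(2). If the projection $x(t)$ of our curve is not constant, then by analyticity $x(t_*)\neq x(0)$ for small $t_*>0$. We take a small ball $V$ around $x(t_*)$ and let $T\to\infty$ in case (a). This gives $\xi_*=0$, which is absurd.

If $x(t)$ is constant, then by analyticity the maximal Hamilton curve, defined on some interval $(t_-,t_+)$, stays in $\Char P$ and over the center of $\Omega_0$. Case (b) with $V=\Omega_0$ gives
\[
|\xi(t_2)|^{d-1}(t_2-t_1)\leq C\qquad\text{for }t_-<t_1<t_2<t_+ .
\]
Since $d$ is even, $t\mapsto(x(-t),-\xi(-t))$ is also a Hamilton curve in $\Char P$. So the same bound holds with $\xi(t_1)$ in place of $\xi(t_2)$. The second bound shows that $t_+<\infty$, and the first that $\xi(t)$ stays bounded as $t\to t_+$. Since $|\dot\xi|\leq C|\xi|^d$, it also stays away from $0$. This contradicts the maximality of the curve. \qed

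\section{Remarks}\label{Remarks}

\subsection{Matrices of operators}\label{Matrices}
Theorem \ref{Main} depends on the unknown function being scalar. Let $L=D_1+ix_1^2D_2$. Both $L$ and $L^*$ are subelliptic in $\R^2$ with gain $1/3$. In $\R^3$ consider the symmetric first order operator
\[
\mathbf P=\begin{pmatrix}D_3&L^*\\L&-D_3\end{pmatrix},\qquad\mathbf P^2=\begin{pmatrix}L^*L+D_3^2&0\\0&LL^*+D_3^2\end{pmatrix}.
\]
Since $\|\mathbf Pv\|_0^2=\|Lv_1\|_0^2+\|L^*v_2\|_0^2+\|D_3v\|_0^2$, it is subelliptic with gain $1/3$.

Let $\psi>0$ be the ground state of $D^2+x^4+2x$ on $\R$, with eigenvalue $E\geq0$. Following Baouendi and Goulaouic \cite{BG}, put
\[
u(x)=\int_1^\infty e^{i\eta x_2}\,\psi(\eta^{1/3}x_1)\,e^{(\sqrt Ex_3-1)\eta^{1/3}}\,d\eta
\]
for $x$ near $0$. Then $(L^*L+D_3^2)u=0$, so $(u,0)$ is annihilated by $\mathbf P^2$ and is an analytic vector of $\mathbf P$. It is not analytic, because $D_2^ku(0)$ grows like $(3k+2)!$.

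\subsection{Final Remarks}
Without accretivity, weak subellipticity is not necessary for the theorem of iterates. Let $L$ be as above, acting in $\R^2$. Its subellipticity gives, for $U\Subset U'$,
\[
\|L^{2k+1}u\|_{L^2(U)}\leq C\bigl(\|L^{2k+2}u\|_{L^2(U')}+\|L^{2k}u\|_{L^2(U')}\bigr).
\]
So the analytic vectors of the square of $L$ are analytic vectors of $L$, and hence analytic. On the other hand, \eqref{Sub} fails for any operator with a double characteristic point, as one sees by inserting Gaussian wave packets concentrated at that point. A necessary and sufficient condition for arbitrary systems of higher order remains to be found.

We also do not claim that the exponents in Theorem \ref{Ultra} are optimal. For one operator of principal type with order $d$ and gain $\eps$, Baouendi and M\'etivier \cite{BM} obtain the Gevrey index $s'=(ds-1+\eps)/(d-1+\eps)$ for all $s\geq1$. We do not know whether this holds for every subelliptic system.

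\end{document}
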